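\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\BC}{B^{\mathbb C}}
\newcommand{\Rel}{\mathsf R}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Op}{\operatorname{Op}}

\title[Orbit equivalence and analytic conjugacy]{Orbit Equivalence and Analytic Conjugacy of Expanding Group Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Ga$ be a countable group of volume preserving real analytic diffeomorphisms of a closed manifold $M$. Assume that the action is strongly expanding. This $C^1$-open condition can be met on every closed oriented manifold of dimension at least two, and it allows $\Ga$ to be free. We prove that every measurable stable orbit equivalence with another analytic action is, up to moving points along orbits, locally analytic on an open set of full measure. For minimal actions on simply connected manifolds, orbit equivalence therefore implies analytic conjugacy. For minimal actions in general we compute the outer automorphism group of the orbit relation. If the action is minimal, $M$ is simply connected and $\Ga$ is a free product, the associated ${\rm II}_1$ factor determines the manifold, the group and the action.
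\end{abstract}

\maketitle

\section{Introduction and Statement of the Main Results}

Let a countable group $\Ga$ act ergodically on a probability space $(X,\mu)$, preserving the measure, and let $\Rel_{X,\Ga}$ be the orbit relation. The group $\Out\Rel_{X,\Ga}$ consists of the measure preserving transformations which permute the orbits, modulo those which fix almost every orbit. It contains the image $\mathsf A^*(X,\Ga)$ of the normalizer of $\Ga$. Extending work of Gefter \cite{Ge}, Furman \cite{Fu2} computed $\Out\Rel_{X,\Ga}$ for the standard actions of higher rank lattices on tori and on homogeneous spaces of Lie groups. In these examples every outer class is given by an algebraic map of the space or of a covering space.

The proofs rest on Zimmer's cocycle superrigidity and on Ratner's theorem. The conclusion, however, makes sense for any group of diffeomorphisms, and one may ask whether the measurable orbit relation remembers the manifold and the action. We show that in the real analytic category it does, for an open class of actions. No lattice and no homogeneous structure is involved.

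The following notation is used throughout.
\begin{itemize}
\item \emph{Analytic} means real analytic. $M$ is a closed, connected, oriented analytic manifold of dimension $d\ge2$, with an analytic volume form $\mu$ of mass one. $\Ga$ is a countable group of analytic diffeomorphisms of $M$ preserving $\mu$.
\item $N$ is any connected analytic manifold and $\La$ is any countable group of analytic diffeomorphisms of $N$. We give $N$ the Lebesgue measure class. Both actions are essentially free, by analyticity.
\item An \emph{orbit map} is a measurable map $\theta:M\to N$ with $\theta(\Ga x)\subset\La\theta(x)$ for a.e.\ $x$. A \emph{stable orbit equivalence} is a measure class preserving bijection between positive measure subsets of $M$ and $N$ which identifies the restricted orbit relations.
\item We fix a Riemannian metric with volume $\mu$. For $\xi\in T_x^*M$ put $\ga\xi=\xi\circ(D_x\ga)^{-1}$, and let $\|\ga\|_x$ be the norm of this map on $T_x^*M$.
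\item $\tilde\Ga$ is the group of all lifts of elements of $\Ga$ to the universal cover $\tilde M$, and similarly for $\tilde\La$.
\end{itemize}

\begin{defn}
The group $\Ga$ is \emph{strongly expanding} if the following two conditions hold.
\begin{itemize}
\item[(E1)] For $0<j<d$, it preserves no probability measure on the bundle of tangent $j$-planes of $M$.
\item[(E2)] There are $T\ge1$ and a finitely supported symmetric probability measure $p$ on $\Ga$ such that for all $x$ and all unit $\xi\in T^*_xM$
\[
p\{\ga: |\ga\xi|>\|\ga\|_x/T\}>\tfrac12,\qquad p\{\ga:|\ga\xi|\le1\}<(10T)^{-2}.
\]
\end{itemize}
\end{defn}

Condition (E2) says that a random element is very likely to expand a given covector, and is likely to do so at nearly the maximal rate. Examples are listed in Proposition~\ref{P:examples}.

\begin{thm}\label{T:conj}
Let $\Ga$ be strongly expanding and minimal on $M$, and let $M$ and $N$ be simply connected. For every stable orbit equivalence $\theta$ between $(M,\Ga)$ and $(N,\La)$ there is an analytic diffeomorphism $h:M\to N$ such that
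\[
h\Ga h^{-1}=\La\qquad\text{and}\qquad\theta(x)\in\La h(x)\ \text{ a.e.}
\]
\end{thm}

More generally, the coupling associated with $\theta$ (cf.\ \cite{Fu1}) is always a manifold.

\begin{thm}\label{T:coupling}
Let $\Ga$ be strongly expanding and let $\theta$ be a stable orbit equivalence between $(M,\Ga)$ and $(N,\La)$. Then $\dim N=d$, and there is an analytic $d$-manifold $Z$ with commuting, free, properly discontinuous analytic actions of $\Ga$ and $\La$, together with equivariant analytic covering maps
\[
\pi:Z\to Z/\La=M_0,\qquad \pi':Z\to Z/\Ga=N_0 .
\]
Here $M_0\subset M$ and $N_0\subset N$ are open and invariant, $\mu(M_0)=1$, and $\theta(\pi z)\in\La\pi'(z)$ for a.e.\ $z$ over the domain of $\theta$.

If both actions are minimal, then $\theta$ is induced by an analytic diffeomorphism $h:\tilde M\to\tilde N$ with $h\tilde\Ga h^{-1}=\tilde\La$.
\end{thm}

\begin{cor}\label{C:out}
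Let $\Ga$ be strongly expanding and minimal. Then
\[
\Out\Rel_{M,\Ga}\cong\mathcal N(\tilde\Ga)/\tilde\Ga,
\]
where $\mathcal N(\tilde\Ga)$ is the normalizer of $\tilde\Ga$ in the group of volume preserving analytic diffeomorphisms of $\tilde M$. If $M$ is simply connected, then $\Out\Rel_{M,\Ga}=\mathsf A^*(M,\Ga)$.
\end{cor}

\begin{cor}\label{C:factor}
Let $M$, $\Ga$, $N$ be as in Theorem~\ref{T:conj}, and let $\Ga$ be a free product of two infinite groups. Let $\La$ preserve a finite volume on $N$. If $L^\infty(N)\rtimes\La$ is stably isomorphic to $L^\infty(M)\rtimes\Ga$, then the two actions are analytically conjugate.
\end{cor}

For instance, a factor obtained in this way from an exotic sphere does not come from any volume preserving analytic action on the standard sphere.

These results are deduced from a regularity theorem for arbitrary orbit maps. It assumes no injectivity, and no integrability of the rearrangement cocycle.

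\begin{thm}\label{T:main}
Let $\Ga$ be strongly expanding and let $\theta:M\to N$ be an orbit map. Then there is an open $\Ga$-invariant set of full measure, every point of which has a neighborhood $U$ and an analytic map $f:U\to N$ with $\theta(x)\in\La f(x)$ for a.e.\ $x\in U$.
\end{thm}

\begin{prop}\label{P:examples}
\begin{itemize}
\item[(a)] Strong expansion passes to larger groups. A strongly expanding group contains a finite set all of whose $C^1$-small analytic volume preserving perturbations generate strongly expanding groups.
\item[(b)] Finitely generated Zariski dense subgroups of ${\rm SL}_d(\Z)$ are strongly expanding on $\mathbb T^d$. So are those of a connected, non-compact, center-free simple Lie group $G$, acting on a compact quotient of $G$ by a lattice.
\item[(c)] If $d=2$ and $\Ga$ carries a finitely supported symmetric measure $p$ with $\sum p(\ga)\log|D_x\ga\,v|>0$ for all unit vectors $v$, then $\Ga$ is strongly expanding.
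\item[(d)] Every $(M,\mu)$ admits a minimal strongly expanding group which is a free product of finitely many, and at least two, copies of $\Z^2$.
\end{itemize}
\end{prop}

\begin{rems}
(a) The actions in Proposition~\ref{P:examples}(c) are minimal if the support of $p$ generates a group without finite orbits (Chung \cite{Ch}). So Theorem~\ref{T:conj} applies to all such actions on $S^2$.

(b) The closed null sets in Theorem~\ref{T:coupling} cannot be avoided, since a finite orbit may be removed or blown up \cite{KL}. Nor can the coverings. For cocompact lattices $\Ga,\La\subset G$ the manifold $Z=G$ couples $(G/\La,\Ga)$ with $(\Ga\backslash G,\La)$, and for $\La=\Ga$ this gives the extra outer automorphism found in \cite{Fu2}.

(c) Analyticity of both actions is used in an essential way, and we prove no $C^\infty$ version. Condition (E2) is used only in section~\ref{S:etale}.
\end{rems}

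Besides \cite{Fu1,Fu2}, orbit equivalences of actions on homogeneous spaces were determined by Popa and Vaes \cite{PV1}, Ioana \cite{Io2}, and Drimbe and Vaes \cite{DV}. The closest result to ours is Ioana's. It treats strongly ergodic translation actions of dense subgroups on Lie groups and needs no rigidity of the acting group. Its proof uses the commuting right translations, which have no counterpart here. Smoothness of \emph{continuous} conjugacies to algebraic actions of Zariski dense groups is due to Gorodnik, Hitchman and Spatzier \cite{GHS}.

Strong expansion is a variant of expansion on average, studied in \cite{DK,Ch,Po,ES}. Spectral gap and ergodicity under such hypotheses were obtained by DeWitt, Dolgopyat and Zhang \cite{DD,DDZ}. Our proof also borrows the microlocal defect measures of Tartar and G\'erard \cite{Ta,Ger}, the regularized weights of radial estimates (cf.\ \cite{GL}), and Journ\'e's idea of interpolating on grids \cite{Jo}.

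\subsection*{Organization of the paper}
Section~\ref{S:gen} collects preliminary facts. In section~\ref{S:etale} we show that invariant sets of finite volume in a space of germs over $M$ are open. This reduces Theorem~\ref{T:main} to finding an analytic map which agrees with $\theta$ on a set of positive measure. To find it, we approximate $\theta$ by holomorphic maps on portions of small balls. Section~\ref{S:scales} shows that approximation on a small portion of some balls implies approximation on most of most balls. In section~\ref{S:blowup} we prove that the blow-ups of $\theta$ are polynomials, which gives approximation to every finite order. Section~\ref{S:main} improves this to arbitrary accuracy at a fixed scale and proves Theorem~\ref{T:main}. The rigidity statements are deduced in section~\ref{S:rigid}, and the examples are treated in section~\ref{S:ex}.

\section{Generalities}\label{S:gen}

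Using finitely many relatively compact, volume preserving analytic charts, identify a conull open subset of $M$ with a bounded open set $X\subset\R^d$, so that $\mu$ becomes Lebesgue measure. Using a countable atlas of $N$, view an orbit map as a Borel map $\theta:X\to\R^e$, extended by zero outside $X$. For each $\ga$ there is then a countable measurable partition of $X$ (mod $0$) such that on each piece
\begin{equation}\label{e:equiv}
\theta(\ga x)=\la_{\ga,x}(\theta(x)),
\end{equation}
where $\la_{\ga,x}$ is an analytic diffeomorphism between open subsets of $\R^e$ depending only on the piece. Almost every $x$ is a density point of its piece and a point of approximate continuity of $\theta$. Let $\la'_{\ga,x}$ be the derivative of $\la_{\ga,x}$ at $\theta(x)$. All choices below can be made measurably by the standard selection theorems.

We write $B(x,r)$ and $\BC(x,r)$ for real and complex balls. A \emph{$\beta$-portion} of a set is a subset of relative measure at least $\beta$. Holomorphic maps are taken real at real points. The \emph{oscillation} of a map is the diameter of its image. By the Schwarz lemma, dividing the radius by a large constant divides the oscillation by a comparable constant.

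\begin{lem}\label{L:small}
Let $h=f+q$, where $f$ is holomorphic on $\BC(x,R)$ with $|f|\le1$, and $q$ is a polynomial of degree $<j$. If $|h|\le\de$ on a $\beta$-portion of $B(x,\ep)$, then for $\ep\le r\le R/2$
\[
\sup_{\BC(x,r)}|h|\le(Cr/\ep)^j\bigl(\de+(\ep/R)^j\bigr),\qquad C=C(d,\beta).
\]
\end{lem}

\begin{proof}
On $\BC(x,r)$ the map $f$ is within $2(r/R)^j$ of its Taylor polynomial $f_0$ of degree $<j$. The Remez inequality \cite{BG} and the Bernstein--Walsh inequality bound $f_0+q$ on $\BC(x,r)$ by $(Cr/\ep)^j$ times its supremum on the given portion.
\end{proof}

The next statement is Fubini's theorem.

\begin{lem}\label{L:sub}
Suppose that a $\beta$-portion $E_x$ of $B(x,r)$ is given for each $x$ in a set of measure $\ge\beta$, and let $r'\le r$. Then there is $\beta'=\beta'(d,\beta)>0$ and a set of points $x'$ of measure $\ge\beta'$, for each of which some $E_x$ with $|x-x'|\le2r$ contains a $\beta'$-portion of $B(x',r')$.
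\end{lem}

\begin{lem}\label{L:dir}
Assume {\rm(E1)}. There are integers $a_0,b$ such that for every large $L$ one can find $\ga_1,\dots,\ga_d\in\Ga$, a set $X_L\subset X$ of measure $\ge1/b$, and unit vectors $v_i(x)$, $x\in X_L$, with
\[
|\det(v_1,\dots,v_d)|\ge1/b,\qquad |D_x\ga_i\,v_i|\le1/L,\qquad\|D_x\ga_i\|\le L^{a_0}.
\]
\end{lem}

\begin{proof}
By compactness some finite symmetric set $S\subset\Ga$ already satisfies (E1). Consider the random walk with steps uniform in $S$.

Suppose that its Lyapunov exponents all vanish on an $S$-invariant set $Y$ of positive measure. Let $\mathcal M$ be the averaging operator of the walk in the unitary Koopman representation on $L^2(\mathbb P(TM)|_Y)$. Jensen's inequality gives $\langle\mathcal M^n1,1\rangle\ge e^{-o(n)}$. So there are almost invariant unit vectors, and their squares accumulate at an invariant probability measure, contrary to (E1).

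Since volume is preserved, the Oseledets stable space $E^s(\omega,x)$ is therefore non-zero for a.e.\ point $x$ and path $\omega$. The smallest subspace containing $E^s(\omega,x)$ for a.e.\ $\omega$ depends $S$-equivariantly on $x$, so it is $\R^d$ by (E1). Hence, for $d$ independent paths, there is with positive probability a basis of unit vectors $v_i\in E^s(\omega_i,x)$. On a smaller event of positive probability the determinant is bounded below, and the first $n$ steps of $\omega_i$ contract $v_i$ by $e^{-cn}$ for all $n\ge n_0$. Take $n=\lceil c^{-1}\log L\rceil$ and fix the paths by Fubini's theorem.
\end{proof}

\section{Invariant Sets in \'Etale Spaces}\label{S:etale}

\begin{prop}\label{P:open}
Assume {\rm(E2)}. Let $\Ga$ act on a Hausdorff, second countable manifold $Z$, and let $\pi:Z\to M$ be an equivariant local diffeomorphism. Then every invariant measurable set $K\subset Z$ of finite $\pi^*\mu$-measure is, mod $0$, a union of connected components of $Z$. In particular $\Ga$ is ergodic on $M$.
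\end{prop}

\begin{proof}
The pulled back metric on $Z$ may be incomplete. Let $w_0(z)$ be the supremum of the $r\le r_0$ for which $\pi$ has a continuous section through $z$ over $B(\pi z,r)$. This function is positive and locally $1$-Lipschitz. If $r_0$ is small, transporting sections by $\ga\in\operatorname{supp}p$ gives $w_0(\ga z)\ge w_0(z)/(1.1\|\ga\|_{\pi z})$. Replace $w_0$ by a regularized distance $w$, with $|w/w_0-1|\le1/10$ and $|\nabla^jw|\le C_jw^{1-j}$. Then
\begin{equation}\label{e:w}
w(\ga z)\ge\frac{w(z)}{2\|\ga\|_{\pi z}}\qquad(\ga\in\operatorname{supp}p).
\end{equation}

Divide the metric by $w^2$. The new metric has bounded geometry, and the elements of $\operatorname{supp}p$ have bounded derivatives of all orders. On each small ball $\pi^*\mu$ is a constant multiple of a uniformly smooth positive density. So the uniform calculus of properly supported pseudodifferential operators \cite{Sh} applies on $L^2(Z,\pi^*\mu)$. The new norm of a covector is $w|\xi|$. With $\langle t\rangle=(1+t^2)^{1/2}$ and $0<\ep<1$, put
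\[
m_\ep=\frac{\langle w|\xi|\rangle}{\langle\ep w|\xi|\rangle},\qquad J_\ga=\frac{m_\ep\circ\ga}{m_\ep},\qquad v_\ep=\Op(m_\ep)1_K\in L^2.
\]
The $m_\ep$ form a bounded family of symbols of order $1$, and the $J_\ga$ form a bounded family of order $0$. If $\|v_\ep\|$ stays bounded as $\ep\to0$, then $1_K\in H^1_{loc}$. An indicator function in $H^1_{loc}$ is locally constant, and we are done.

Suppose that $\|v_\ep\|\to\infty$ along a sequence. For a bounded family $a=(a_\ep)$ of symbols of order $0$, take an ultralimit
\[
\nu(a)=\lim\langle\Op(a_\ep)v_\ep,v_\ep\rangle/\|v_\ep\|^2 .
\]
Operators of order $-1$ map $v_\ep$ to a bounded family. Hence $\nu$ is a state on the commutative algebra of such families modulo lower order. It is given by a probability measure on the spectrum $\Omega$ of the uniform completion. The elements of $\operatorname{supp}p$ act on $\Omega$, and homogeneous symbols lifted from $M$ give an equivariant map $\Omega\to S^*M$. Since $K$ is invariant, $v_\ep\circ\ga=\Op(J_\ga)v_\ep+O(1)$. Thus $\nu(a)=\nu((a\circ\ga)J_\ga^2)$, that is, $\nu(\ga E)=\int_EJ_\ga^2\,d\nu$.

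Let $E_\ga=\{|\ga\xi|\le|\xi|\}\subset\Omega$. Then $\ga$ maps the complement of $E_\ga$ into $E_{\ga^{-1}}$. The Cauchy--Schwarz inequality and (E2) give
\[
\sum_\ga p(\ga)\int J_\ga\,d\nu\le\sum_\ga p(\ga)\bigl(\nu(E_\ga)^{1/2}+\nu(E_{\ga^{-1}})^{1/2}\bigr)\le\frac1{5T}.
\]
On the other hand $m_\ep$ increases with $w|\xi|$, while $m_\ep/(w|\xi|)$ decreases. So (\ref{e:w}) gives $J_\ga\ge|\ga\xi|/(2\|\ga\|_{\pi z}|\xi|)$. By (E2) the same sum is at least $1/(4T)$, a contradiction.
\end{proof}

\section{Strong Ergodicity at Small Scales}\label{S:scales}

From here until Proposition~\ref{P:analytic} we use only (E1) and ergodicity.

In this section and the next, objects depend on a suppressed index $n\to\infty$, and we pass freely to subsequences. Let $\ep\to0$. A statement about pairs $(x,y)$ holds \emph{at scale $\ep$} if it holds, for every fixed $\ka$, when $x$ is uniform in $X$ and $y$ is uniform in $B(x,\ka\ep)$. A random quantity $b$ is \emph{tight} if $\lim_{t\to\infty}\limsup_n\operatorname{Prob}(|b|>t)=0$. \emph{Cubes} are the cubes of the standard grid with the given side.

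\begin{lem}\label{L:rigid}
Let $F$ be measurable maps from $X$ to the unit sphere of a real Hilbert space. Assume that
\begin{itemize}
\item[(a)] for each $\ga$, $\ |F(\ga x)-F(\ga y)|-|F(x)-F(y)|\to0$ in probability at scale $\ep$;
\item[(b)] for each $\eta>0$ there is $r$ such that for large $n$, after removing a set of measure $\eta$ from $X$, the image of each cube of side $\ep$ is covered by $r$ balls of radius $\eta$.
\end{itemize}
Then $|F(x)-F(y)|\to0$ in probability at scale $\ep$.
\end{lem}

\begin{proof}
Fix $\ga$ and an integer $\ka$. By (b), off a small set, each cube $Q$ of side $\ka\ep$ is a union of boundedly many pieces of non-negligible measure on which $F$ is almost constant. Pick a random point in each piece. By (a), for most $Q$, the map $F\circ\ga$ is also almost constant on most of each piece, and the values of $F$ and $F\circ\ga$ at the chosen points have nearly the same Gram matrices. Hence there are orthogonal operators $U_Q$ with
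\begin{equation}\label{e:unitary}
\sum_Q\int_Q|F\circ\ga-U_QF|^2\to0 .
\end{equation}
By a diagonal argument this holds, for all $\ga$, for cubes of some side $\ell\to0$ with $\ell/\ep\to\infty$.

Extend $F$ by zero. If the conclusion fails, $|\hat F|^2$ has mass at least $c>0$ at frequencies $|\xi|\ge c/\ep$. By the pigeonhole principle choose $s$ with $\ep\ll s\ll\ell$ such that its mass in each annulus $C^{-1}\le s|\xi|\le C$ tends to zero. Let $\psi$ be smooth, equal to $0$ near $0$ and to $1$ near $\infty$. For $a\in C_c^\infty(X\times S^{d-1})$ put
\[
a_s(x,\xi)=a(x,\xi/|\xi|)\,\psi(s|\xi|),\qquad\nu(a)=\lim\langle\Op(a_s)F,F\rangle .
\]
The $a_s$ are bounded as symbols of order $0$ and tend to zero as symbols of order $1/2$. So the remainders in the formulas for products, adjoints and changes of variables tend to zero in operator norm. Symbols supported in the above annuli contribute nothing. It follows that $\nu$ is a positive measure. Its projection to $X$ is dominated by a multiple of $\mu$, because $F$ is bounded, and its mass is at least $c$.

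The kernel of $\Op(a_s)$ decays rapidly at distances large compared with $s$. Since $s\ll\ell$, we have
\[
\langle\Op(a_s)G,G\rangle=\sum_Q\langle\Op(a_s)1_QG,1_QG\rangle+o(1)
\]
for uniformly bounded $G$ supported in a fixed bounded set. To see this, remove strips of width $\sqrt{s\ell}$ along the faces of the cubes. By (\ref{e:unitary}) we may therefore replace $F$ by $F\circ\ga$ in the definition of $\nu$. The change of variables formula now shows that $\nu$ is a $\Ga$-invariant measure on $S^*M$. This contradicts (E1) for $j=d-1$.
\end{proof}

\begin{cor}\label{C:tight}
Let $b:X\to[1,\infty]$. Suppose that for all $\ga$, $t$, $\eta$ there is $t'$ with $\limsup_n\mu\{b\le t,\ b\circ\ga>t'\}\le\eta$. If $\liminf_n\mu\{b\le t\}>0$ for some $t$, then $b$ is tight.
\end{cor}

\begin{proof}
Otherwise, along a subsequence, the sets $\{b\le t_n\}$ with $t_n\to\infty$ slowly are asymptotically invariant and have measures bounded away from $0$ and $1$. Let $F$ be $1$ on these sets and $-1$ elsewhere in $X$. Lemma~\ref{L:rigid} applies for every sequence $\ep\to0$. By the Kolmogorov--Riesz criterion the $F$ are precompact in $L^2$. A limit point contradicts ergodicity.
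\end{proof}

Now fix an orbit map $\theta$.

\begin{defn}
A triple $(\ep,R,\de)$ with $\ep\le R$ is \emph{$\beta$-good} if for every $x$ in a subset of $X$ of measure $\ge\beta$ there is a holomorphic map $f:\BC(x,R)\to\mathbb C^e$ of oscillation $\le1$ with $|\theta-f|\le\de$ on a $\beta$-portion of $B(x,\ep)$. We call $f$ an \emph{approximant}.
\end{defn}

Given also an integer $k\ge1$, a \emph{$b$-patch at $x$} is a holomorphic map $f$ of oscillation $\le1$ on $\BC(x,R/b)$ whose \emph{contact set}
\[
\{y\in B(x,b\ep):|\theta(y)-f(y)|\le b^k\de\}
\]
contains $x$ and has measure at least $\ep^d/b$. In the next lemma $k$ may depend on $n$.

\begin{lem}\label{L:patch}
Let $R\to0$, $R/\ep\to\infty$, $\de^{1/k}\to0$ and $\de\ge(\ep/R)^k$. Let $(\ep,R,\de)$ be $\beta$-good for a fixed $\beta>0$. Then, along a subsequence, there are $b(x)$-patches $f_x$ at $x$ such that $b(x)$ and $(|\theta(y)-f_x(y)|/\de)^{1/k}$ are tight at scale $\ep$.
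\end{lem}

\begin{proof}
Choose $b(x)$ to be the least integer for which there is a patch $f_x$ at $x$, or $\infty$ if there is none. An approximant is a patch, with bounded $b$, at each point where it is $\de$-close to $\theta$. So $b$ is bounded on a set of measure at least $\beta^2/2$. By (\ref{e:equiv}) and the Schwarz lemma, $f\mapsto\la_{\ga,x}\circ f\circ\ga^{-1}$ takes $t$-patches at $x$ to $t'$-patches at $\ga x$, outside a set of small measure if $t'$ is large. By Corollary~\ref{C:tight}, $b$ is tight.

\emph{Patches are essentially unique.} Fix $t$ and $\ka$. Let $Q$ be a cube of side $\ka\ep$ and let $Q^*$ be its $t\ep$-neighborhood. On $t$-patches at points of $Q$ consider the metric
\[
\mathsf d_Q(f,g)=\bigl(\sup\nolimits_{Q^*}|f-g|/\de\bigr)^{1/k}.
\]
By Lemma~\ref{L:small}, a bound for $(|f-g|/\de)^{1/k}$ on any fixed portion of $Q^*$ gives a bound for $\mathsf d_Q(f,g)$. Among sufficiently many contact sets, two overlap in a fixed portion of $Q^*$. Hence every $t$-patch is within distance $t_1$ of one of $r$ patches $f_1,\dots,f_r$, where $r$ and $t_1$ depend only on $t$ and $\ka$.

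If two $t$-patches at the same point $x$ are near $f_i$ and $f_j$, then $x$ lies in the set $\{|f_i-f_j|\le(2t+2t_1)^k\de\}$. Either this set contains less than an $\eta/r^2$-portion of $Q$, or $\mathsf d_Q(f_i,f_j)$ is bounded in terms of $t,\ka,\eta$. So, outside an $\eta$-portion of $Q$, any two $t$-patches at the same point are a bounded distance apart.

\emph{Nearby patches agree.} Put $\mathsf d(x,y)=(\sup_{B(x,\ep)}|f_x-f_y|/\de)^{1/k}$. By uniqueness, the distance between $f_{\ga x}$ and $\la_{\ga,x}\circ f_x\circ\ga^{-1}$ is tight. Also $\la_{\ga,x}=\la_{\ga,y}$ with probability tending to one. Thus a bound for $\mathsf d(x,y)$ gives a bound for $\mathsf d(\ga x,\ga y)$, outside an event of small probability.

We may assume that the law of $\mathsf d$ converges on $[0,\infty]$ for each integer $\ka$. Choose $t_n\to\infty$ so slowly that $\operatorname{Prob}(\mathsf d\le t_n)$ tends to the limit mass of $[0,\infty)$, for each $\ka$. Call $x,y$ \emph{linked} if $\mathsf d(x,y)\le t_n$. Then being linked is asymptotically $\Ga$-invariant at scale $\ep$.

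Given $s_0$, there is $s\in[s_0,2^{r^2}s_0]$ such that no $\mathsf d_Q(f_i,f_j)$ lies in $(s,2s]$. Then $\mathsf d_Q\le s$ is an equivalence relation on $f_1,\dots,f_r$. It partitions $\{x\in Q:b(x)\le t\}$ into at most $r$ classes. If $t$ and then $s_0$ are large, lying in one class agrees with being linked, for all but a small proportion of the pairs in a common cube. Now let $\ka\to\infty$ slowly, with this proportion $o(\ka^{-d})$. We obtain partitions of $X$ for which the two notions agree with probability tending to one at scale $\ep$.

Let $F$ send the classes to distinct vectors of an orthonormal basis. Hypothesis (a) of Lemma~\ref{L:rigid} is the invariance of linking, and (b) follows from the bound on $r$. By that lemma, $x$ and $y$ are linked with probability tending to one. So $\mathsf d$ is tight. Since $|\theta(y)-f_y(y)|\le b(y)^k\de$, the assertion follows.
\end{proof}

\begin{cor}\label{C:boost}
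For every $\eta>0$ there is $C$ with the following property. If $k\ge1$, $C\ep\le R\le1/C$, $\de\ge(\ep/R)^k$ and $(\ep,R,\de)$ is $\eta$-good, then $(\ep,R/C,C^k\de)$ is $(1-\eta)$-good.
\end{cor}

\begin{proof}
Take counterexamples with $C=n$. If $\de^{1/k}\to0$, they contradict Lemma~\ref{L:patch}. Otherwise $C^k\de\ge1$ along a subsequence, and constant maps are approximants, by approximate continuity.
\end{proof}

\section{Blow-ups and Approximation of Finite Order}\label{S:blowup}

Let $L^0$ be the space of measurable maps $\R^d\to\R^e$ with local convergence in measure. Let $\mathcal P_k\subset L^0$ be the space of polynomial maps of degree $\le k$. Write $\Delta_uW=W(\cdot+u)-W$.

\begin{prop}\label{P:blowup}
Fix $k\ge0$. Let $R\to0$, $\de\to0$, $(\ep/R)^{k+1}=o(\de)$, and let $(\ep,R,\de)$ be $\frac12$-good. Let $f_x$ be given by Lemma~\ref{L:patch} with exponent $k+1$, and put
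\[
W_x(v)=(\theta-f_x)(x+\ep v)/\de .
\]
Then the distance in $L^0$ from $W_x$ to $\mathcal P_{k+1}$ tends to zero in probability.
\end{prop}

\begin{proof}
Suppose that $h$ is holomorphic and bounded on a ball of radius comparable to $R$, and is $O(\de)$ on a fixed portion of $B(x,\ka\ep)$. By Taylor's formula, $h(x+\ep\,\cdot)/\de$ is a bounded element of $\mathcal P_k$, up to a locally uniform $o(1)$. Apply this to $f_{x+\ep u}-f_x$ and to $f_{\ga x}\circ\ga-\la_{\ga,x}\circ f_x$. Modulo tight elements of $\mathcal P_k$ and terms tending to zero in probability, we get
\begin{equation}\label{e:W}
W_{x+\ep u}(v)\equiv W_x(v+u),\qquad W_{\ga x}\Bigl(\frac{\ga(x+\ep v)-\ga x}{\ep}\Bigr)\equiv\la'_{\ga,x}W_x(v).
\end{equation}

\emph{Step 1: the laws of $W_x$ on $L^0$ are tight.}
In each cube $Q$ of side $\ep$ choose a typical patch $f_Q$, so that the map $V$ equal to $(\theta-f_Q)/\de$ on $Q$ is tight on $X$. By the Kolmogorov--Riesz criterion it suffices to show that $V(y)-V(x)\to0$ in probability at every scale $t=o(\ep)$.

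Suppose that this fails. For rational $\ell\in(\R^e)^*$ let $g_\ell=1_Xe^{i\ell V}$. Some $g_\ell$ has Fourier mass bounded below at frequencies $\ge c/t$. Choose $s$ with $t\ll s\ll\ep$ such that every $g_\ell$ has vanishing mass in every annulus $C^{-1}\le s|\xi|\le C$. Split $g_\ell$ into its low and high frequency parts. The low part at $x+sv$ is asymptotically independent of $v$. The high part disappears when integrated against a test function of $v$. So the joint distribution of $(x,v,V(x+sv)-V(x))$ has a limit of the form $dx\,dv\,\tau_x$, where $\tau_x$ is a probability measure on $\R^e$ independent of $v$. It is not the point mass at $0$ for a set of $x$ of positive measure. By (\ref{e:W}), at scale $s$
\[
V(\ga y)-V(\ga x)-\la'_{\ga,x}(V(y)-V(x))\to0
\]
in probability. Hence $\tau_{\ga x}=(\la'_{\ga,x})_*\tau_x$.

A probability measure $\tau$ determines an inner product on the span of its support, naturally under linear isomorphisms. Indeed, on the dual of this span put $2c=\inf_{\ell\ne0}\tau\{w:\ell w\ne0\}>0$. By Fatou's lemma the set $\{\ell:\int\min(1,|\ell w|)\,d\tau\le c\}$ is a bounded neighborhood of $0$, and we take the ellipsoid of least volume containing it.

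Extend the inner product of $\tau_x$ to $\R^e$ and write its norm as $|S_xw|$. Let $\Phi$ map $\R^e$ into a Hilbert space so that $\langle\Phi w,\Phi w'\rangle=\exp(-|w-w'|^2)$, and put $F(x)=\Phi(S_xV(x))$. At scale $s$ we have $S_y-S_x\to0$ in probability. Also $V(y)-V(x)$ approaches the span of $\tau_x$, on which $\la'_{\ga,x}$ is isometric. So $F$ satisfies (a) of Lemma~\ref{L:rigid} at scale $s$. It satisfies (b) because $V$ is tight. The lemma forces $\tau_x$ to be the point mass at $0$, a contradiction.

\emph{Step 2: the limit fields.}
Let $\int\delta_x\otimes P_x\,dx$ be a limit of the joint laws of $x$ and the class of $W_x$ in $L^0/\mathcal P_k$. By (\ref{e:W}), each $P_x$ is translation invariant, and $P_{\ga x}$ is the image of $P_x$ under $W\mapsto\la'_{\ga,x}\circ W\circ(D_x\ga)^{-1}$. Define
\[
\phi_x(u,\ell)=\int\!\!\int_{[0,1]^d}\min\bigl(1,|\Delta_u^{k+2}\ell W(v)|\bigr)\,dv\,dP_x(W).
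\]
This is a continuous function of $(u,\ell)$, and $\phi_x(0,\ell)=0$. By translation invariance the cube may be replaced by any set of volume one. Hence
\begin{equation}\label{e:phi}
\phi_{\ga x}(D_x\ga\,u,\ell)=\phi_x(u,\ell\circ\la'_{\ga,x}).
\end{equation}
Let $U_x$ be the subspace of those $\ell$ with $\phi_x(\cdot,\ell)=0$. Then $\phi_x$ depends only on $\ell$ modulo $U_x$. By Fr\'echet's theorem on measurable solutions of difference equations, $\ell\in U_x$ means that $\ell W$ is almost surely a polynomial of degree $\le k+1$. So we must prove that $U_x=(\R^e)^*$. Assume the contrary. By ergodicity $U_x$ is then a proper subspace for a.e.\ $x$.

\emph{Step 3: degenerate pairs exist.}
Call $(u,\ell)$ \emph{degenerate} at $x$ if $u\ne0$, $\ell\notin U_x$, and $\phi_x(tu,\ell)=0$ for all $t\in\R$. We claim that such a pair exists at a.e.\ $x$. If not, take a compact set $K$ of positive measure, with no degenerate pairs, on which $\phi_x$ and $U_x$ depend continuously on $x$.

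The derivatives $D_x\ga$ with $x,\ga x\in K$ are unbounded. Otherwise $\sup_{\ga x\in K}|D_x\ga\,v|$ would be an invariant measurable norm. Its John ellipsoids would then give an invariant probability measure on $\mathbb P(TM)$, contrary to (E1).

So take $x_i$ and $y_i=\ga_ix_i$ in $K$ with $A_i=D_{x_i}\ga_i\to\infty$. As $|\det A_i|=1$, also $A_i^{-1}\to\infty$. By (\ref{e:phi}) there are $\ell_i\perp U_{y_i}$ and $\ell_i'\perp U_{x_i}$ with
\[
\phi_{y_i}(A_iu,\ell_i)=\phi_{x_i}(u,\ell_i')\ \text{ for all }u,\qquad\max(|\ell_i|,|\ell_i'|)=1.
\]
Interchanging $x_i$ and $y_i$ if necessary, assume $|\ell_i|=1$. Choose unit vectors $u_i$ with $A_i^{-1}u_i\to0$. Then $\phi_{y_i}(tu_i,\ell_i)\to0$ for every $t$. A limit point of $(y_i,u_i,\ell_i)$ gives a degenerate pair over $K$. This proves the claim.

\emph{Step 4: conclusion.}
Let $U'_x$ be the span of the functionals occurring in degenerate pairs. Call a finite non-empty tuple $(u_1,\dots,u_r)$ of non-zero vectors \emph{annihilating} if
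\[
\Delta_{t_1u_1}^{k+2}\cdots\Delta_{t_ru_r}^{k+2}\,\ell W=0\quad P_x\text{-a.s., for all }t_i\in\R,\ \ell\in U_x'.
\]
Such tuples exist: take degenerate pairs whose functionals form a basis of $U_x'$. Let $\Sigma_x\subset(\R^d)^*$ be the intersection of the sets $u_1^\perp\cup\dots\cup u_r^\perp$ over all annihilating tuples. By the Noetherian property finitely many tuples $(u_{j1},u_{j2},\dots)$ suffice. So $\Sigma_x$ is a finite union of proper subspaces, depending equivariantly on $x$. By (E1), $\Sigma_x=\{0\}$ a.e. This means that for every choice $\sigma$ of one entry from each of these tuples, the vectors $u_{j\sigma(j)}$ span $\R^d$.

We work in the group algebra of the discrete group $\R^d$, with augmentation ideal $I$. Let $J_{ji}$ be the ideal generated by the $\Delta_{tu_{ji}}^{k+2}$, $t\in\R$, and let $\mathfrak a_\sigma=\sum_jJ_{j\sigma(j)}$. Then
\[
\prod_\sigma\mathfrak a_\sigma\subset\sum_j\prod_iJ_{ji}.
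\]
Indeed, suppose that a term in the expansion of the left side omits some factor $J_{j\sigma_0(j)}$ for each $j$. Then it contains no factor from $\mathfrak a_{\sigma_0}$, which is absurd.

Thus $\prod_\sigma\mathfrak a_\sigma$ annihilates $\ell W$ almost surely, for $\ell\in U_x'$. A measurable function annihilated by $\mathfrak a_\sigma$ is a polynomial of degree $\le k+1$ in each coordinate of some basis. It is therefore annihilated by $I^{d(k+1)+1}$. Replacing the factors one at a time, we find that a power of $I$ annihilates $\ell W$. So $\ell W$ is a polynomial. Then each $\Delta_u^{k+1}\ell W$ is a random polynomial with a translation invariant law, and hence is constant. So $U_x'\subset U_x$, contrary to Step 3.
\end{proof}

\begin{prop}\label{P:finite}
For every $k$ and every $\eta>0$, the triple $(\ep,\ep^{1/4},\ep^k)$ is $(1-\eta)$-good for all small $\ep$.
\end{prop}

\begin{proof}
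Fix $k\ge0$. We first show that there is $C$ such that for each $\ka\ge1$ there is $c>0$ with the following property. If $(\ep,R,\de)$ is $\frac12$-good and
\begin{equation}\label{e:range}
R,\de\le c,\qquad c^{-1}(\ep/R)^{k+1}\le\de\le(\ep/R)^k,
\end{equation}
then $(\ep/\ka,R/C,C\ka^{-k-1}\de)$ is $\frac12$-good.

It is enough to consider sequences with $c\to0$. Let $f$ be an approximant at $x$. By Proposition~\ref{P:blowup} and the first paragraph of its proof, for most such $x$ the map $(\theta-f)(x+\ep\,\cdot)/\de$ is $o(1)$-close in measure to some $q\in\mathcal P_{k+1}$. This map is bounded by $1$ on half of the unit ball, so the coefficients of $q$ are bounded by a constant $C_1$ independent of $\ka$. Add to $f$ the part of $\de\,q((\cdot-x)/\ep)$ of degree $\le k$. The result has oscillation $\le C_2$ on $\BC(x,R)$, because $\de\le(\ep/R)^k$. It is within $C_2\ka^{-k-1}\de$ of $\theta$ on most of $B(x,\ep/\ka)$. The Schwarz lemma and Corollary~\ref{C:boost} give the asserted property.

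We now prove by induction on $k$ that $(\ep,\ep^{1/4},\ep^{3k/4})$ is $(1-\eta)$-good for small $\ep$. For $k=0$ use constant maps. For the inductive step take $\ka=C^{8(k+1)}$. Start from a $\frac12$-good triple $(\ep_0,\ep_0^{1/4},\de_0)$ with $\ep_0$ small, where $\de_0=\ep_0^{3k/4}$ if $k\ge1$ and $\de_0=c$ if $k=0$. It satisfies (\ref{e:range}). The substitution
\[
(\ep,R,\de)\mapsto(\ep/\ka,\ R/C,\ \ka^{-k-7/8}\de)
\]
preserves both (\ref{e:range}) and $\frac12$-goodness. So we get $\frac12$-good triples at the scales $\ep_i=\ka^{-i}\ep_0$, with $R_i\ge c'\ep_i^{1/8}$ and $\de_i=C'\ep_i^{k+7/8}$. For $\ep_i\le\ep\le\ka\ep_i$ the triple $(\ep,R_i,\de_i)$ is $\frac12\ka^{-d}$-good. Corollary~\ref{C:boost} with exponent $k+2$ completes the step, since $k+7/8>3(k+1)/4$.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:main}

We shall compose approximants with maps $\la_{\ga,x}$ whose complex domains are not under control. The next lemma allows this without shrinking the radius by more than a fixed factor.

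\begin{lem}\label{L:osc}
For every $\beta>0$ there is $C$ such that for all $H,\sigma,\eta>0$ there are $k_0,\ep_0$ with the following property. Let $\ep\le\ep_0$ and $C\ep\le R\le\sqrt\ep$. For $x$ outside a set of measure $\eta$, every holomorphic map of oscillation $\le H$ on $\BC(x,R)$ which is within $(\ep/R)^{k_0}$ of $\theta$ on a $\beta$-portion of $B(x,\ep)$ has oscillation $\le\sigma$ on $\BC(x,R/C)$.
\end{lem}

\begin{proof}
Compare such a map $f$ with an approximant $g$ for $(\ep,\ep^{1/4},\ep^{k_0})$ given by Proposition~\ref{P:finite}. The oscillation of $g$ on $\BC(x,R)$ is at most $2\ep^{1/4}$. Also $|f-g|\le2(\ep/R)^{k_0}$ on a $\beta/2$-portion of $B(x,\ep)$. By Lemma~\ref{L:small}, $|f-g|\le3(H+3)2^{-k_0}$ on $\BC(x,R/C)$.
\end{proof}

The next lemma uses contraction to pass from scale $\ep$ to scale $L\ep$. It is essential that $a$, $\beta$, $\eta_0$ and $C$ do not depend on $L$.

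\begin{lem}\label{L:grid}
There are an integer $a$ and constants $\beta>0$, $\eta_0\in(0,\beta/2)$ and $C$ such that, with $m=16a$, the following holds. For every large $L$ there are $C_L,k_0,\ep_0$ such that if $(\ep,A\ep,\de)$ is $(1-\eta_0)$-good and
\[
\ep\le\ep_0,\qquad C\le A\le\ep^{-1/2},\qquad A^{-k}\le\de\le A^{-k_0},
\]
then for each $x$ in a set of measure $\ge\beta$ there are a $\beta$-portion $E$ of $B(x,L\ep)$ and polynomial maps $F_j$ of degree $<dmj$ with
\begin{equation}\label{e:grid}
|\theta-F_j|\le C_LL^{aj}\bigl(C^k\de+A^{-mj}\bigr)\quad\text{on }E,\text{ for all }j\ge1.
\end{equation}
\end{lem}

\begin{proof}
Use the notation of Lemma~\ref{L:dir}. Put $\tau=L^{-a_0-1}$ and $a=d(a_0+1)+1$. Let $\la_i=\la_{\ga_i,x}^{-1}$. We pass to a subset $X'\subset X_L$ of measure $\ge1/(2b)$ on which, for some $\sigma>0$ and $C_L$, each $\la_i$ is holomorphic and $C_L$-Lipschitz on $\BC(\theta(\ga_ix),4\sigma)$, and each $\ga_i$ is holomorphic and bounded on $\BC(x,\sigma)$.

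\emph{A random grid.} Choose $x$ uniformly in $X'$ and use the coordinates
\[
z(t)=x+\frac{L\ep}{8d}\sum_it_iv_i(x).
\]
For each $i$ choose independently $s_{i0}$ uniform in $[0,1]$, and $s_{il}$ uniform in $[\frac{2l-1}{2m},\frac{2l}{2m}]$ for $1\le l\le m$. Consider the grid $\prod_i\{s_{i0},\dots,s_{im}\}$ and the coordinate lines through its points. For each such line, in direction $i$ say, let $t^*$ be its point with $t^*_i=0$. Choose $y$ uniformly in $B(\ga_iz(t^*),\ep/2)$. Take an approximant $f_y$ at $y$, if there is one, and attach to the line the map
\[
g(t)=\la_i\bigl(f_y(\ga_iz(t))\bigr).
\]

For small $\ep$, the map $\ga_i\circ z$ sends the real $\tau$-neighborhood of the segment $0\le t_i\le1$ of the line into $B(\ga_iz(t^*),\ep/2)$. Let $t'$ be a grid point on the line, or a uniform point in the $\tau$-ball around one. Given $x$, the law of $z(t')$ is at most $C$ times the uniform law on $B(x,L\ep)$, with $C$ depending only on $d,b,m$. Since $\ga_i$ preserves volume, the law of $(y,\ga_iz(t'))$ is at most a similar constant times the law of a uniform point $y$ together with a uniform point of $B(y,\ep)$.

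Together with Lemma~\ref{L:osc}, approximate continuity and (\ref{e:equiv}), this shows that each of the following requirements fails with probability at most $C\eta_0$, once $k_0$ is large and $\ep_0$ is small.
\begin{itemize}
\item[(i)] For a given line, $f_y$ exists and maps $\BC(y,A\ep/C)$ into $\BC(\theta(\ga_ix),3\sigma)$.
\item[(ii)] For a given line and a given grid point $t$ on it, $|\theta(z(t'))-g(t')|\le C_L\de$ for $t'=t$ and for three quarters of the $t'\in B(t,\tau)$.
\end{itemize}
The number of requirements depends only on $d$ and $m$. Choose $\eta_0$ so that all of them hold with probability at least $1/2$.

\emph{Interpolation.} Assume that they hold. By (i) and Lemma~\ref{L:dir}, the map $g$ of a line in direction $i$ is holomorphic, with oscillation $\le C_L$, on the polydisc
\[
|t_i|\le A/C,\qquad|t_l-t^*_l|\le\tau A/C\quad(l\ne i).
\]
Here the non-linear part of $\ga_i\circ z$ is negligible, since $A\ep\le\sqrt\ep$. Let $g,g'$ belong to two lines through a grid point $t$. By (ii) and Lemma~\ref{L:small} they differ by at most $C_LC^k\de$ on the polydisc of radius $\tau$ about $t$. So their Taylor coefficients at $t$ satisfy
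\begin{equation}\label{e:switch}
|g^{[\alpha]}(t)-g'^{[\alpha]}(t)|\le C_L\tau^{-dj}C^k\de\qquad(\alpha_1,\dots,\alpha_d<j).
\end{equation}

Consider Hermite interpolation in one variable, matching the Taylor coefficients of order $<j$ at $s_{i1},\dots,s_{im}$. The nodes are $1/(2m)$-separated, so the basis polynomials are bounded by $C^j$ on $[0,1]$. By Hermite's contour formula, a function bounded by $1$ on the disc of radius $A/C$ is interpolated on $[0,1]$ with error at most $(C'/A)^{mj}$. For $\alpha_i=0$ we apply this to the restriction of $g^{[\alpha]}$ to its line. The error is at most $C_L\tau^{-dj}(C'/A)^{mj}$.

Let $t^0=(s_{10},\dots,s_{d0})$. Replace $\theta(z(t^0))$ by $g(t^0)$ for the line in the first direction, and interpolate along this line. This expresses it through Taylor coefficients at the points $(s_{1l},s_{20},\dots,s_{d0})$, $l\ge1$. At each of these points pass to the line in the second direction by (\ref{e:switch}), interpolate again, and so on. After $d$ steps we arrive at the value at $t^0$ of a tensor product interpolant $F_j\circ z$. The total error is at most
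\[
C_L(C/\tau)^{dj}\bigl(C^k\de+(C'/A)^{mj}\bigr),
\]
which gives (\ref{e:grid}) at $z(t^0)$ when $L$ is large.

The polynomials $F_j$ depend only on $x$, on the nodes $s_{il}$ with $l\ge1$, and on the lines through the points they form. By Fubini's theorem, for a quarter of the $x\in X'$ these data can be fixed so that (\ref{e:grid}) holds, for all $j$, for a quarter of the $t^0\in[0,1]^d$. This gives $E$, with $\beta$ depending only on $d$ and $b$.
\end{proof}

From now on \emph{good} means $(1-\eta_0)$-good. Let $\mathrm G(k,\rho)$ be the statement that
\[
\bigl(\ep,\ \ep^{7/8}\rho^{1/8},\ (\ep/\rho)^k\bigr)\ \text{ is good for all }\ep\le\rho .
\]
By Proposition~\ref{P:finite} it holds for each $k$ with some $\rho\le1$. We first bound the dependence of $\rho$ on $k$.

\begin{lem}\label{L:double}
There are $k_1$ and $c\in(0,1)$ such that $\mathrm G(k,\rho)$ implies $\mathrm G(2k,c\rho)$ for all $k\ge k_1$ and $\rho\le1$.
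\end{lem}

\begin{proof}
We choose large constants $\ka$, $L$, $k_1$ and a small constant $c_1$, in this order. Constants denoted by $C$ do not depend on them, nor on $k$ and $\rho$. Put $A(\ep)=(\rho/\ep)^{1/8}$. Call $H\ge1$ \emph{admissible} if $(\ep,\ep A(\ep),HA(\ep)^{-16k})$ is good for all $\ep\le\rho$. By Proposition~\ref{P:finite} and $\mathrm G(k,\rho)$, some $H$ is admissible. The error can then be taken to be
\[
\de(\ep)=\min\bigl(A(\ep)^{-8k},HA(\ep)^{-16k}\bigr).
\]

We claim that $H$ can be replaced by $H/2$ at all scales $\ep\le c_1\rho/\ka$. At larger scales $H_0=(\ka/c_1)^k$ works, by $\mathrm G(k,\rho)$. So the claim implies that $\max(H/2,H_0)$ is admissible. By iteration $H_0$ is admissible, which proves the lemma with $c=c_1/\ka$.

Let $r\le c_1\rho$, $A=A(r)$ and $\de'=HA^{-16k}$. We need the error $\frac12\ka^{-2k}\de'$ at scale $r/\ka$. If $\de'\ge2\ka^kA^{-8k}$, this follows from $\mathrm G(k,\rho)$. So assume that
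\begin{equation}\label{e:delta}
\de'\le2\ka^kA^{-8k}.
\end{equation}
Apply Lemma~\ref{L:grid} at scale $r/L$, with error $\de(r/L)$, exponent $16k$ and $j=\lceil k/a\rceil$. It gives polynomials $F$ of degree $\le Ck$ such that
\[
|\theta-F|\le C_LL^{k+a}C^kL^{-2k}\de'\le\ka^{-4k}\de'
\]
on a $\beta$-portion $E$ of $B(x,r)$. For a set of these $x$ of measure $\ge\beta/2$ there is also an approximant $f$ for $(r,Ar,\de')$. Then $|F-f|\le2\de'$ on a $\beta/2$-portion of $B(x,r)$. By Lemma~\ref{L:small}, $|F-f|\le C^k\de'$ on $\BC(x,4r)$.

For $|x'-x|\le2r$ let $q$ be the Taylor polynomial of $F-f$ at $x'$ of degree $<4k$. Cauchy's estimates give
\[
|\theta-f-q|\le C^k\ka^{-4k}\de'\quad\text{on }E\cap B(x',r/\ka).
\]
They also give $|q|\le C^k\de'A^{4k}$ on $\BC(x',Ar)$, and this is at most $1$ by (\ref{e:delta}) if $c_1$ is small. By Lemma~\ref{L:sub} and the Schwarz lemma, the triple $(r/\ka,Ar/C,C^k\ka^{-4k}\de')$ is $\beta'$-good for a fixed $\beta'>0$. By Corollary~\ref{C:boost} with exponent $32k$, it is good after $C$ is increased. For large $\ka$ we have $Ar/C\ge(r/\ka)A(r/\ka)$ and $C^k\ka^{-4k}\le\frac12\ka^{-2k}$. This proves the claim.
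\end{proof}

\begin{lem}\label{L:up}
For every large $A$ there are $k_2,\ep_2$ such that for $k\ge k_2$ and $\ep\le\ep_2$, if $(\ep,A\ep,A^{-k})$ is good then $(A\ep,A^2\ep,A^{-\lceil k/7\rceil})$ is good.
\end{lem}

\begin{proof}
Apply Lemma~\ref{L:grid} with $L=A^2$, and put $r=L\ep$ and $J=\lfloor k/(2m)\rfloor$. We have $L^{aj}=A^{mj/8}$. So for large $A$
\[
|\theta-F_j|\le2C_LA^{-mj/2}\quad\text{on }E\qquad(1\le j\le J).
\]
In particular $|\theta-F_J|\le A^{-k/5}$ on $E$ for large $k$.

Let $C_0$ be a large constant independent of $A$. By the Remez and Bernstein--Walsh inequalities,
\[
|F_{j+1}-F_j|\le4C_L(CC_0)^{dm(j+1)}A^{-mj/2}\quad\text{on }\BC(x,C_0r).
\]
For large $A$ this is summable in $j$. For most $x$ the oscillation of $F_1$ on this ball is bounded as well, by the same inequalities and approximate continuity. So the oscillation of $F_J$ there is bounded independently of $k$ and $\ep$. By Lemma~\ref{L:osc} it is at most $1$ on $\BC(x,C_0r/C)$, for a set of $x$ of measure $\ge\beta/2$.

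By Lemma~\ref{L:sub}, the triple $(A\ep,(C_0/C-2)r,A^{-k/5})$ is $\beta'$-good for a fixed $\beta'>0$. If $C_0$ is large, Corollary~\ref{C:boost} with exponent $k$ shows that $(A\ep,r,C^kA^{-k/5})$ is good. Since $C$ does not depend on $A$, the lemma follows.
\end{proof}

\begin{prop}\label{P:analytic}
There are a ball $B\subset M$ and an analytic map $f:B\to N$ which agrees with $\theta$ on a set $E$ of positive measure.
\end{prop}

\begin{proof}
By Lemma~\ref{L:double}, $\mathrm G(2^ik_1,c^i\rho)$ holds for some $\rho$ and all $i$. Fix $A$ as in Lemma~\ref{L:up}, so large that $\omega=\log(1/c)/\log A$ satisfies $7^\omega<2$. For $\ep=c^i\rho A^{-8}$ the triple $(\ep,A\ep,A^{-k})$ is good with $k=2^{i+3}k_1$. After $\omega i+O(1)$ applications of Lemma~\ref{L:up} the scale lies in $[\ep_2/A,\ep_2]$. Throughout, the exponent stays above a constant times $(2/7^\omega)^i$, which tends to infinity.

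We thus have good triples $(r_i,Ar_i,\de_i)$ with $\de_i\to0$ and, along a subsequence, $r_i\to r>0$. Some $x$ has approximants $f_i$ for infinitely many $i$. They are uniformly bounded, so by Montel's theorem a subsequence converges to a holomorphic map $f$ on $\BC(x,2r)$. The points $y\in B(x,2r)$ with $|\theta(y)-f_i(y)|\le\de_i$ for infinitely many $i$ in this subsequence form a set of positive measure. On this set $\theta=f$. Finally restrict to a subset of positive measure on which a single chart of $N$ is used, and to a small ball about one of its density points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The action is ergodic by Proposition~\ref{P:open}, so Proposition~\ref{P:analytic} applies. Consider the germs of analytic maps from $M$ to $N$, modulo composition with elements of $\La$. Write $[g]_x$ for the class of the germ of $g$ at $x$. By analytic continuation, two sections $x\mapsto[g]_x$ and $x\mapsto[g']_x$ over a connected open set are equal or disjoint. So these classes form a Hausdorff \'etale space over $M$. The group $\Ga$ acts on it by $\ga[g]_x=[g\circ\ga^{-1}]_{\ga x}$. Put
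\[
Z=\Ga\cdot\{[f]_x:x\in B\},\qquad K=\Ga\cdot\{[f]_x:x\in E\}.
\]

For a.e.\ $x\in E\cap\ga^{-1}E$ there is $\la\in\La$ such that $x$ is a density point of the set $\{f\circ\ga=\la\circ f\}$. Then $\ga[f]_x=[f]_{\ga x}$. So, after a null set is removed from $E$, the projection to $M$ is injective on $K$. Thus $K$ has finite volume.

By Proposition~\ref{P:open}, $K$ contains $[f]_x$ for a.e.\ $x\in B$. For such $x$ there is $\ga$ with $\ga x\in E$ and $f(x)\in\La f(\ga x)=\La\theta(x)$. The open set $\Ga B$ has full measure by ergodicity, and on $\ga B$ we use the map $f\circ\ga^{-1}$.
\end{proof}

\section{Proofs of Theorems~\ref{T:conj} and \ref{T:coupling} and of the Corollaries}\label{S:rigid}

\begin{proof}[Proof of Theorem~\ref{T:coupling}]
By ergodicity we may extend $\theta$ to an orbit map on $M$, by first moving each point along its orbit into the domain of $\theta$. Let $f:U\to N$ be given by Theorem~\ref{T:main}. On some set of positive measure $f$ is injective and preserves the measure class. So the generic rank of $f$ equals both $d$ and $\dim N$. Shrinking $U$, we may assume that $f$ is an analytic diffeomorphism of a ball $U$ onto an open set $U'$.

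For $x,y$ in a conull subset of $U$ we have $y\in\Ga x$ if and only if $f(y)\in\La f(x)$. Hence on each component of $U\cap\ga^{-1}U$ an identity $f\circ\ga=\la\circ f$ holds on a set of positive measure, and so on the whole component. The same is true with the roles of $\Ga$ and $\La$ reversed.

Put $M_0=\Ga U$ and $N_0=\La U'$. Let $Z$ be the space of all germs of the maps $\la\circ f\circ\ga$, and let $\pi$ and $\pi'$ assign to a germ its source and its target. Both groups act on $Z$ by composition. By the previous paragraph, the part of $Z$ over $\ga^{-1}U$ is the union of the sheets $\la\circ f\circ\ga$, $\la\in\La$. These sheets are disjoint, since an element of $\La$ is determined by any of its germs. So $\pi$ is a principal $\La$-covering of $M_0$. By symmetry $\pi'$ is a principal $\Ga$-covering of $N_0$. The relation to $\theta$ holds by construction.

If both actions are minimal, then $M_0=M$ and $N_0=N$. A component $Z^0$ of $Z$ covers both manifolds. Its universal cover identifies $\tilde M$ with $\tilde N$, and this identification is $h$. Since $\La$ permutes the components of $Z$ transitively, the stabilizer of $Z^0$ in $\Ga\times\La$ maps onto $\Ga$. The kernel is the deck group of $Z^0\to M$. So the lifts of the elements of this stabilizer form the group $\tilde\Ga$. By symmetry they also form $\tilde\La$.
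\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:conj}]
Here $M_0=M$ is simply connected, so $\pi:Z^0\to M$ is a diffeomorphism. Then $\pi'(Z^0)$ is open and compact, and so equals $N$. As $N$ is simply connected, $\pi':Z^0\to N$ is a diffeomorphism as well. Put $h=\pi'\circ(\pi|_{Z^0})^{-1}$. The stabilizer of $Z^0$ is the graph of an isomorphism $\Ga\to\La$ which $h$ intertwines.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:out}]
The relation $\Rel_{M,\Ga}$ is the restriction of the ergodic relation $\Rel_{\tilde M,\tilde\Ga}$ to a fundamental domain $D$ of $\pi_1(M)$. For $h\in\mathcal N(\tilde\Ga)$, the sets $hD$ and $D$ have the same volume. So an element of the full group carries $hD$ to $D$. Composing it with $h$ defines a homomorphism $\mathcal N(\tilde\Ga)\to\Out\Rel_{M,\Ga}$, as in \cite[\S2]{Fu2}.

This homomorphism is onto by Theorem~\ref{T:coupling}. Indeed, the diffeomorphism produced there preserves volume, because it agrees piecewise with lifts of $\theta$ composed with elements of $\tilde\Ga$. If $h$ lies in the kernel, it agrees with an element of $\tilde\Ga$ on a set of positive measure, and so everywhere.
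\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:factor}]
Ioana \cite{Io1} proved that for every free ergodic probability measure preserving action of $\Ga_1*\Ga_2$, with $|\Ga_1|\ge2$ and $|\Ga_2|\ge3$, the crossed product has a unique Cartan subalgebra up to unitary conjugacy. For free groups this is due to Popa and Vaes \cite{PV2}. The subalgebra $L^\infty(N)$ is Cartan because $\La$ acts essentially freely. By \cite{FM} the two actions are stably orbit equivalent, and Theorem~\ref{T:conj} applies.
\end{proof}

\section{Proof of Proposition~\ref{P:examples}}\label{S:ex}

(a) By compactness, (E1) holds for a finite subset of $\Ga$. It persists under perturbation, since a limit of invariant measures is invariant. In (E2) the first probability is lower semicontinuous and the second is upper semicontinuous, jointly in $\xi$ and in the law of $\ga$ for the $C^1$ topology. So (E2) persists as well.

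\medskip
For (b) and (c) let $\ga_n$ be the random walk of a finitely supported symmetric measure $p$. Suppose that, uniformly in the unit covector $\xi$,
\begin{equation}\label{e:lyap}
\liminf\tfrac1n\,\mathbb E\log|\ga_n\xi|>0,\qquad\mathbb E\log\bigl(\|\ga_n\|_x/|\ga_n\xi|\bigr)=o(n).
\end{equation}
By Azuma's inequality the first condition gives $\operatorname{Prob}(|\ga_n\xi|\le e^{cn})\le e^{-cn}$ for some $c>0$ and all large $n$. By Markov's inequality the second gives the first inequality of (E2), with $T=e^{o(n)}$. So the law of $\ga_n$ satisfies (E2) for large $n$.

\medskip
(b) The derivative cocycle is the standard or the adjoint representation. It is unbounded and strongly irreducible. So (\ref{e:lyap}) is Furstenberg's theorem on random matrix products \cite[Ch.~III]{BL}. A $\Ga$-invariant measure on a Grassmannian is invariant under the Zariski closure, and is then supported on its fixed points \cite[\S3.2]{Zi}. There are no such points, which gives (E1).

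\medskip
(c) The area form identifies vectors with covectors. So the hypothesis gives the first condition in (\ref{e:lyap}). It also gives (E1), since by symmetry of $p$ the function $\sum p(\ga)\log|D_x\ga\,v|$ has mean zero for any invariant measure on $\mathbb P(TM)$.

Let $\xi,\xi'$ be orthonormal. The sine of the angle between $\ga_n\xi$ and $\ga_n\xi'$ is $1/(|\ga_n\xi||\ga_n\xi'|)$, which is exponentially small in mean. The increments of $\log(|\ga_n\xi'|/|\ga_n\xi|)$ are bounded by a constant times this sine. So the second expectation in (\ref{e:lyap}) is bounded.

\medskip
(d) We randomize a single diffeomorphism, in the spirit of \cite{Po,ES}, and work first with smooth fields. The flows of divergence-free vector fields realize, locally in a volume preserving chart, all unimodular affine maps near the identity. So they have no common invariant measure on a Grassmann bundle. By compactness there are divergence-free fields $Y_1,\dots,Y_r$ with two properties: finitely many rational time maps of their flows $\varphi^i$ satisfy (E1), and their lifts span the tangent spaces of $\mathbb P(T^*M)$.

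Let $h=(\varphi^1_{t_1}\cdots\varphi^r_{t_r})^{\pm1}$, with $t$ uniform in a small cube and a random sign. The law of the image under $h$ of any point of $\mathbb P(T^*M)$ has uniformly bounded density. For a volume preserving diffeomorphism $g$ let $\ga=h'g^{\pm1}h$, where $h'$ is an independent copy of $h$ and the sign is random. This law is symmetric. The unit covectors $\zeta$ at $y$ with $|g\zeta|\le\|g\|_y/s$ have measure $O(1/s)$. So the first inequality in (E2) holds with some $T$ independent of $g$, and for every $s$
\[
\operatorname{Prob}(|\ga\xi|\le1)\le C\bigl(1/s+\mu\{y:\min(\|g\|_y,\|g^{-1}\|_y)\le s\}\bigr).
\]

Fill most of $M$ with finitely many disjoint coordinate balls. On each of them put $Y_0=\psi(|x|^2)(x_1\partial_2-x_2\partial_1)$, where $\psi'\ne0$ inside the ball and $\psi$ vanishes to infinite order on its boundary. The derivatives of the flow $\varphi^0$ of $Y_0$ tend to infinity a.e.\ in these balls. Taking for $g$ a map $\varphi^0_t$ with $t$ a large integer gives the second inequality in (E2). As in (a), we may replace the law of the times $t_i$ by a law on finitely many rational points. Let $n$ be a common denominator of all the times used.

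All these properties survive a $C^2$-small perturbation of $Y_0,\dots,Y_r$. Take an analytic metric with volume $\mu$. Let $\mathcal H$ be the image of the divergence-free $L^2$ fields under the time one heat operator of the Hodge Laplacian. This is a Hilbert space of analytic fields, dense among the smooth divergence-free ones. Choose the perturbed fields in $\mathcal H$, and let $\Ga$ be generated by the maps $\varphi^i_t$ with $t\in\frac1n(\Z+\sqrt2\,\Z)$. This group is strongly expanding. It is minimal, because its closure contains the flows and the fields span $TM$.

Finally, fix a non-trivial reduced word in the $r+1$ copies of $\Z^2$. There are smooth fields for which it is not the identity. Indeed, take fields with a common zero whose linear parts are large hyperbolic elements of $\mathfrak{sl}_2(\R)$ with distinct eigenlines, and apply the ping-pong lemma. By density there is such a tuple in $\mathcal H^{r+1}$. The word depends analytically on the parameter along each line in $\mathcal H^{r+1}$. So the closed set of tuples for which it is trivial has empty interior. By Baire's theorem the perturbation can be chosen so that $\Ga$ is the free product. \qed

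\end{document}
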